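# Disjoint paths in tournaments are fixed-parameter tractable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given a semicomplete digraph on $n$ vertices and $k$ pairs of terminals, we decide in time $2^{O(k\log k)}n^{O(1)}$ whether the pairs can be joined by vertex-disjoint paths. Fixed-parameter tractability was open even for tournaments. In the same time we find such paths of maximum total weight, for any non-negative vertex weights. This gives a polynomial algorithm for a longest $(x,y)$-path in a semicomplete digraph, and proves the conjecture of Bang-Jensen, Manoussakis and Thomassen on Hamiltonian cycles through $k$ prescribed arcs.

## 1. Introduction

A digraph is *semicomplete* if any two vertices are joined by at least one arc, and a *tournament* if they are joined by exactly one. An *instance* consists of a semicomplete digraph $D$ on a set $V$ of $n$ vertices, distinct *terminals* $s_1,t_1,\dots,s_k,t_k$, and non-negative integer vertex weights. A *solution* is a family $L$ of vertex-disjoint directed paths from $s_i$ to $t_i$, for $1\le i\le k$. Its weight is the weight of $V(L)$. We write $\mathrm{opt}$ for the maximum weight of a solution, or $-\infty$ if there is none.

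**Theorem 1.** *A deterministic algorithm finds a solution of maximum weight, or reports that there is no solution, in $2^{O(k\log k)}n^{O(1)}$ steps.*

Adding or comparing two weights counts as one step.

**Corollary 2.** *In semicomplete digraphs:*

1. *The $k$ vertex-disjoint paths problem can be solved in time $2^{O(k\log k)}n^{O(1)}$. So can its version with congestion $c$, in which each vertex may lie on $c$ paths, for every $c$.*
2. *A longest path from a given vertex $x$ to a given vertex $y$ can be found in polynomial time.*
3. *A Hamiltonian cycle through $k$ prescribed arcs can be found, if one exists, in time $2^{O(k\log k)}n^{O(1)}$.*

### Previous results

**Disjoint paths.** The problem is NP-complete in general digraphs for $k=2$ [7], and W[1]-hard in acyclic digraphs [11]. For semicomplete digraphs, Bang-Jensen and Thomassen [4] solved the case $k=2$. Chudnovsky, Scott and Seymour [5] gave an algorithm for all $k$, with running time $n^{O(k^3)}$.

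Fomin and Pilipczuk [6] proved fixed-parameter tractability for rooted immersion, which generalises the arc-disjoint problem. They also showed that their irrelevant-vertex method fails for vertex-disjoint paths. Gomes, Lopes and Sau [9] proved NP-completeness on tournaments when $k$ is part of the input, and fixed-parameter tractability for congestion $c>k/2$. They record the fixed-parameter tractability of the disjoint case as open.

**Long paths.** Bang-Jensen, Manoussakis and Thomassen [3] gave a polynomial algorithm for Hamiltonian $(x,y)$-paths, which is the case $k=1$ of Corollary 2(3). They conjectured that a polynomial algorithm exists for every fixed $k$; see also [2]. The complexity of the longest $(x,y)$-path problem in tournaments was asked by Bang-Jensen [1, Problem 10.4]. A recent preprint [13] studies it with the number of omitted vertices as a parameter. To my knowledge, all three parts of Corollary 2 were open.

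### Method

We start from the idea behind the linkage theorem of Girão, Popielarz and Snyder [8]. They find pieces of a tournament that either are richly connected or dominate one another. They then show that a vertex-minimal path system uses few vertices of a richly connected piece, so the rest of that piece is free for linking.

Their rerouting permutes the ends of the paths. For prescribed pairs the corresponding statement is false, by the example in [6]. Our remedy is to *first add all arcs* inside the piece and to minimise in the enlarged digraph. For suitable pieces, called hubs, enough is then left free to replace the added arcs by real paths (Sections 3 and 4). Once a hub has been completed, a vertex can be removed (Section 5).

A semicomplete digraph without a hub decomposes into sets that are modules up to $O(k)$ exceptional vertices (Section 6). Dynamic programming then solves the problem (Section 7). The overall reduce-or-decompose scheme goes back to Robertson and Seymour, and is also used in [6, 9]. We do not optimise constants.

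## 2. Tools

Paths are directed, and "disjoint" means vertex-disjoint. We write $u\to v$ if $uv$ is an arc. A nonempty vertex set is *strong* if it induces a strongly connected digraph. A digraph is *$p$-strong* if it has more than $p$ vertices and stays strongly connected after deleting any fewer than $p$ vertices.

A *clique* is a set in which any two vertices are joined by arcs in **both** directions. The digraph $D^Z$ is obtained from $D$ by making $Z$ a clique. Throughout,
$$\ell=20k,\qquad d=1400\ell .$$

Besides Menger's theorem and bipartite matching, we use two published results.

**Theorem A** (Pokrovskiy [10]). *In a $452p$-strong tournament, for any distinct vertices $x_1,y_1,\dots,x_p,y_p$ there are disjoint paths from $x_i$ to $y_i$, for $1\le i\le p$.*

**Theorem B** (Thomassen [12]; see also [2]). *If a 2-strong semicomplete digraph has three internally disjoint $(x,y)$-paths, each of length at least two, then it has a Hamiltonian $(x,y)$-path.*

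**Lemma 2.1.** *Let $G$ be a strong set in $D$, and let $x,y\notin G$ be distinct. Suppose $D[G]$ contains three disjoint paths, each from an out-neighbour of $x$ to an in-neighbour of $y$. Then there is an $(x,y)$-path whose interior is exactly $G$.*

*Proof.* Add to $D[G\cup\{x,y\}]$ all arcs entering $x$ and all arcs leaving $y$. The result is strongly connected, and remains so after deleting $x$ or $y$. It also remains so after deleting a vertex of $G$, because an $(x,y)$-path survives. Theorem B gives a Hamiltonian $(x,y)$-path, and this path uses no added arc. ∎

**Lemma 2.2.** *Let $G$ be a strong set in $D$, and let $H$ be a nonempty proper subset of $G$. There are arcs $h\to r$ and $r'\to h'$, with $h,h'\in H$ and $r,r'\in G\setminus H$, with the following property. If $H'$ is a strong set containing an in-neighbour of $r$ and an out-neighbour of $r'$, then $(G\setminus H)\cup H'$ is strong.*

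*Proof.* The strong components of $D[G\setminus H]$ are linearly ordered, with all arcs going from earlier to later components. Since $G$ is strong, there is an arc $h\to r$ from $H$ to the first component and an arc $r'\to h'$ from the last component to $H$. Every vertex of $G\setminus H$ lies on a walk from $r$ to $r'$ inside $G\setminus H$. ∎

We fix such arcs and call $h,h'$ the *anchors* of $(G,H)$. If $H=G$, there are no anchors. In either case, $(G\setminus H)\cup H'$ is strong for every strong set $H'$ containing the anchors.

## 3. Hubs can be completed

Let $Z,\Lambda\subseteq V$. A vertex of $\Lambda$ is *attached* if it lies in $Z$, or if it has both an in-neighbour and an out-neighbour in $Z\setminus\Lambda$. We call $\Lambda$ *light for $Z$* if it has at most $\ell$ attached vertices. This notion is the same in $D$ and in $D^Z$.

If $Z$ is a clique, a solution with the fewest vertices is light, because two attached vertices far apart on one path give a shortcut. To handle weights we need a little more: the vertices removed by shortcuts must stay in one strong set.

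**Lemma 3.1.** *Let $K$ be a clique with $|K|\ge d$. Let $L_0$ be a solution that uses an arc inside $K$, or has a path with at least six vertices in $K$. Then $V(L_0)\cup K$ can be partitioned into the vertex set of a solution $L$ and a strong set $G$ such that:*

1. *$L$ uses an arc inside $K$;*
2. *each path of $L$ has at most five vertices in $K$;*
3. *$V(L)$ is contained in a set that is light for $K$.*

*Proof.* We maintain a partition of $V(L_0)\cup K$ into the vertex set of a solution $L$ and a set $G$ that either is empty, or is strong and meets $K$. Initially $L=L_0$ and $G=K\setminus V(L_0)$. In each of two cases we will shorten a path $P$ of $L$ between two of its vertices $x$ and $y$. Write $I$ for the set of vertices strictly between $x$ and $y$ on $P$.

*Case 1: some path $P$ has at least six vertices in $K$.* Let $x,y$ be the first and last of them, and put $E=\varnothing$. Let $G'$ be the strong component of $D[G\cup I]$ containing the clique $(G\cup I)\cap K$.

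Suppose Case 1 does not apply. Then $|G\cap K|\ge d-5k$. A *triple* is a walk $f\to v\to f'$ in which $v\in V(L)$ and $f,f'\in G\cap K$ are not anchors of $(G,G\cap K)$. We allow $f=f'$.

*Case 2: there are five disjoint triples $f_i\to v_i\to f_i'$ with $v_1,\dots,v_5$ in this order on one path $P$.* Put $x=v_1$, $y=v_5$ and $E=\{f_1',f_5\}$. The set $G\setminus E$ is strong by Lemma 2.2. Let $G'$ be the strong component of $D[(G\setminus E)\cup I]$ containing it. Then $v_2,v_3,v_4\in G'$.

In both cases $G'\supseteq G\setminus E$, $|G'\cap K|\ge4$ and $|G'\cap I|\ge3$. Since $G'$ is a strong component, $G'\cap I$ is the vertex set of a subpath $J$ of $P$. Let $u$ and $v$ be the vertices just before and just after $J$.

If $u\ne x$, then $u\in I\setminus G'$ and $u$ has an arc into $G'$. So there is no arc from $G'$ to $u$, and therefore $u$ has an arc to every vertex of $G'$. Likewise, if $v\ne y$, then every vertex of $G'$ has an arc to $v$.

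We can thus choose distinct $z,z'\in(G'\cap K)\cup E$, neither an anchor of $(G',G'\cap K)$, with $u\to z\to z'\to v$. Indeed, in Case 2 take $z=f_1'$ if $u=x$, and take $z'=f_5$ if $v=y$. In every other situation any non-anchor of $G'\cap K$ will do.

Replace $J$ by $zz'$, and replace $G$ by $(G'\cup E)\setminus\{z,z'\}$. The new set meets $K$ and is strong by Lemma 2.2. The new solution has fewer vertices and uses an arc inside $K$.

Repeat until neither case applies. Then (1) and (2) hold, and $G$ is nonempty. Take a maximal family of disjoint triples; it has at most $4k$ members. Let $\Lambda$ consist of $V(L)$, the vertices of these triples, and the anchors of $(G,G\cap K)$. Then $|\Lambda\cap K|\le5k+8k+2$. By maximality, every attached vertex outside $K$ is the middle vertex of a chosen triple. So $\Lambda$ has at most $17k+2\le\ell$ attached vertices. ∎

**Definition.** A set $Z$ with $|Z|\ge d$ is a *hub* of $D$ if the following holds. Let $\Lambda$ be light for $Z$. Let $(z_1,z_1'),\dots,(z_g,z_g')$ be pairs of vertices of $Z$, with $z_i\ne z_i'$ and $1\le g\le\ell$; different pairs may overlap or coincide. Then $D-\Lambda$ contains paths $Q_1,\dots,Q_g$ and a strong set $G_0$, all pairwise disjoint, such that:

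- $G_0$ meets $Z$;
- the first vertex of $Q_i$ is an out-neighbour of $z_i$ and of some vertex of $G_0$;
- the last vertex of $Q_i$ is an in-neighbour of $z_i'$ and of some vertex of $G_0$.

The definition is invariant under reversing all arcs.

**Lemma 3.2.** *If $Z$ is a hub of $D$, then $D$ and $D^Z$ have the same value of $\mathrm{opt}$.*

*Proof.* Let $L_0$ be a solution in $D^Z$. It suffices to find a solution in $D$ that covers $V(L_0)$. We may assume that $L_0$ uses an arc inside $Z$. Lemma 3.1, applied in $D^Z$, gives $L$, $G$ and a light set $\Lambda\supseteq V(L)$.

Applying the hub property to single pairs shows that $Z\setminus V(L)$ lies in one strong component $G^*$ of $D-V(L)$. Shortest paths to and from $Z$ in $D^Z[G]$ use only arcs of $D$. Hence $G\subseteq G^*$.

Let $e_1,\dots,e_p$ be the arcs of $L$ inside $Z$, so $1\le p\le4k$. Apply the hub property to the list containing each $e_i$ three times. Let $H$ be the union of $G_0$ and the resulting $3p$ paths. This set is strong, avoids $L$ and meets $Z$, so $H\subseteq G^*$.

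For each $i\ge2$, one of the three paths for $e_i$ contains no anchor of $(G^*,H)$. Insert that path between the ends of $e_i$, and remove its vertices from $G^*$. What remains of $H$ is strong and contains the anchors, so what remains of $G^*$ is strong. It still contains the three paths for $e_1$. By Lemma 2.1 we can insert all of it between the ends of $e_1$. The result is a solution in $D$ with vertex set $V(L)\cup G^*\supseteq V(L_0)$. ∎

## 4. Three kinds of hub

**Lemma 4.1.** *The vertex set $Z$ of a $d$-strong tournament contained in $D$ is a hub.*

*Proof.* Fix $\Lambda$ and the pairs, and work in this tournament. Each of its vertices has at least $d-\ell$ in-neighbours and at least $d-\ell$ out-neighbours in $Z\setminus\Lambda$. So we can greedily choose $6g$ distinct vertices $a_i,c_i,u_j,u_j'$ in $Z\setminus\Lambda$, for $i\le g$ and $j\le2g$, with
$$z_i\to a_i,\qquad c_i\to z_i',\qquad u_{2i-1}\to a_i,\qquad c_i\to u_{2i},\qquad u_j\to u_j'.$$
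The tournament on $Z\setminus\Lambda$ is $(d-\ell)$-strong, and $d-\ell\ge452\cdot3g$. Theorem A gives disjoint paths $Q_i$ from $a_i$ to $c_i$ and $P_j$ from $u_j'$ to $u_{j+1}$, with $j$ taken modulo $2g$. The paths $P_j$ join into a cycle. Take its vertex set as $G_0$. ∎

**Lemma 4.2.** *Let $K$ be a clique with $|K|\ge d$. Let $y,y_1,\dots,y_{3\ell}$ be distinct vertices outside $K$, each with at least $3\ell$ out-neighbours in $K$. Suppose there are distinct $x_1,\dots,x_{3\ell}\in K$ with $x_j\to y_j\to y$. Then $K\cup\{y\}$ is a hub.*

*Proof.* Fix $\Lambda$ and the pairs. Each $y_j$ has an out-neighbour in $K\setminus\Lambda$. So if the path $x_jy_j$ meets $\Lambda$, it contains an attached vertex. Hence at least $2\ell$ of these paths avoid $\Lambda$.

Choose disjoint paths $Q_i$ greedily. If $z_i'=y$, take a path $x_jy_j$ avoiding $\Lambda$, with $x_j\ne z_i$. Otherwise take a single out-neighbour of $y$ in $K\setminus\Lambda$, different from $z_i$ and $z_i'$. Each $Q_i$ uses one vertex of $K$, so a choice is always available.

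Let $G_0$ be the unused part of $K\setminus\Lambda$. It omits at most $2\ell$ vertices of $K$, so it has the required arcs to and from each $Q_i$. ∎

Call a set of arcs *sparse* if each arc can be charged to one of its ends so that no vertex is charged more than $d$ times. Any $p$ vertices span at most $dp$ arcs of a sparse set. In particular:

$(\ast)$ If a sparse set contains all possible arcs from $P$ to a disjoint set $Q$, then $\min(|P|,|Q|)\le2d$.

**Lemma 4.3.** *Let $T$ be a spanning tournament of $D$. Suppose we are given $40d$ disjoint paths of $D$, each with at least three vertices. Let $A$, $B$ and $C$ be the sets of their first, interior and last vertices. Suppose the arcs of $T$ from $A$ to $B$ form a sparse set, and so do the arcs of $T$ from $B$ to $C$. Then a hub can be found in polynomial time.*

*Proof.* Call the given paths *lanes*. A vertex of $B$ is *bad* if it is incident with more than $10d$ arcs of one of the two sparse sets. If one of these sets makes $q$ vertices bad, then $10dq\le d(40d+q)$, so $q<5d$. Discard the at most $10d$ lanes containing a bad vertex. Let $Z$ be the set of interior vertices of the other lanes, so $|Z|\ge30d$. We show that $Z$ is a hub.

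A lane from $a$ to $c$ *serves* $(z,z')$ if $z\to a$ and $c\to z'$. Since $Z$ has no bad vertex, each ordered pair in $Z$ is served by at least $20d$ of the original lanes.

Fix $\Lambda$ and the pairs. We discard further lanes in four steps.

1. Discard the at most $\ell$ remaining lanes whose interior meets $\Lambda$.
2. Discard any $2d+1$ further lanes, and let $F\subseteq Z\setminus\Lambda$ be the set of their interior vertices.
3. Discard the lanes whose first vertex has no in-neighbour in $F$, or whose last vertex has no out-neighbour in $F$. By $(\ast)$ there are at most $4d$ of these.
4. Both ends of each remaining lane now have an in-neighbour and an out-neighbour in $Z\setminus\Lambda$, one in $F$ and one on the lane. So at most $\ell$ remaining lanes meet $\Lambda$. Discard them.

In total at most $16d+2\ell+1\le17d$ lanes have been discarded. So every pair in $Z$ is served by at least $3d>\ell$ surviving lanes. Choose distinct surviving lanes $Q_i$ serving $(z_i,z_i')$.

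Every pair in $F$ is served by a surviving lane that was not chosen. Hence $F$ lies in one strong component $G_0$ of $D-\Lambda-\bigcup_iV(Q_i)$. Step 3 provides the required arcs between $G_0$ and each $Q_i$. ∎

## 5. Removing a vertex from a large clique

**Lemma 5.1.** *Given an instance and a clique $K$ with $|K|\ge d$, one can compute in polynomial time an instance with the same terminals, the same value of $\mathrm{opt}$, and one vertex fewer.*

*Proof.* Let $K^\circ$ be the set of non-terminals in $K$. Give each vertex $v\notin K^\circ$ two *ports*, $v^+$ and $v^-$. The neighbours of $v^+$ are the out-neighbours of $v$ in $K^\circ$. The neighbours of $v^-$ are the in-neighbours of $v$ in $K^\circ$. A port is *small* if it has at most $\ell$ neighbours. Small ports belong to vertices outside $K$. Compute a maximum matching $\mu$ between the small ports and $K^\circ$.

Suppose $|\mu|>12\ell$. Then $6\ell+1$ matched ports have the same sign, and by symmetry we may assume the sign is minus. Each of the corresponding vertices has at least $|K^\circ|-\ell\ge3\ell$ out-neighbours in $K$. One of them, $y$, has at least $3\ell$ in-neighbours among the others. By Lemma 4.2, $K\cup\{y\}$ is a hub. Make it a clique, which preserves $\mathrm{opt}$ by Lemma 3.2, and start again with this larger clique.

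After at most $n$ restarts we have $|\mu|\le12\ell$. Choose two unmatched vertices $a,b\in K^\circ$. **Delete $a$ and add its weight to that of $b$.**

Solutions avoiding both $a$ and $b$ are unaffected. Since weights are non-negative, the following claim shows that $\mathrm{opt}$ neither decreases nor increases.

*Claim. If a solution $L_0$ in $D$ meets $\{a,b\}$, then $D$ has a solution with vertex set $V(L_0)\cup K^\circ$, and one with vertex set $(V(L_0)\cup K^\circ)\setminus\{a\}$.*

If Lemma 3.1 applies to $L_0$ and $K$ because some path has at least six vertices in $K^\circ$, or because $L_0$ uses an arc inside $K^\circ$, run its proof with $K^\circ$ in place of $K$. That proof needs only $|K^\circ|\ge5k+6$, which holds as $|K^\circ|\ge d-2k$. We obtain $L$ and $G$, where $L$ uses an arc inside $K^\circ$. Otherwise put $L=L_0$ and $G=K^\circ\setminus V(L_0)$. In both cases $V(L)$ and the strong set $G$ partition $V(L_0)\cup K^\circ$, and $|V(L)\cap K^\circ|\le5k$.

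A *visit* is a maximal subpath of $L$ inside $K^\circ$. It has a predecessor $u$ and a successor $v$ on $L$. Assign $u^+$ to the first vertex of the visit and $v^-$ to the last. If $(G,G\cap K^\circ)$ has anchors, given by arcs $h\to r$ and $r'\to h'$, also assign $r^-$ to $h$ and $(r')^+$ to $h'$. In total at most $10k+2$ distinct ports are assigned to neighbours.

We now reassign these ports, using the crown argument familiar from kernelization. Let $K'\subseteq K^\circ$ be the set of vertices reachable from $\{a,b\}$ by $\mu$-alternating paths, including $a$ and $b$. Let $N$ be the set of small ports with a neighbour in $K'$. Since $\mu$ is maximum, it matches all of $N$ into $K'\setminus\{a,b\}$.

- An assigned port in $N$ moves to its partner under $\mu$.
- Any other assigned small port keeps its vertex, which lies outside $K'$.
- The remaining assigned ports have more than $\ell$ neighbours. One at a time, each moves to a neighbour that differs from $a$ and from all vertices used so far in the new assignment.

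Now no port is assigned to $a$. Moreover, two ports share a vertex only if they shared that vertex before and it lies outside $K'$.

Replace each visit by the path on the one or two vertices now assigned to its ports. Different visits receive disjoint paths, so we obtain a solution $L'$ avoiding $a$. Some visit of $L$ either contained an arc, or consisted of $a$ or $b$ alone. Its two ports now have different vertices, so $L'$ uses an arc $e$ inside $K^\circ$.

The vertices now assigned to $r^-$ and $(r')^+$, if any, lie outside $V(L')\cup\{a\}$. By Lemma 2.2, both
$$G'=(G\setminus K^\circ)\cup(K^\circ\setminus V(L'))\qquad\text{and}\qquad G'\setminus\{a\}$$
are strong. Each contains three vertices of $K^\circ$. So Lemma 2.1 lets us insert either set between the ends of $e$. This proves the claim. ∎

## 6. A hub or a decomposition

Call $X\subseteq V$ an *exceptional set* for $U\subseteq V$ if every vertex outside $U\cup X$ either has no arc to $U\setminus X$ or has no arc from $U\setminus X$. Since $D$ is semicomplete, all vertices of $U\setminus X$ then have the same in-neighbours and the same out-neighbours outside $U\cup X$. Every superset of an exceptional set is exceptional.

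A *decomposition of width $w$* is a rooted binary tree whose nodes are subsets of $V$, such that:

- the root is $V$ and the leaves are singletons;
- every non-leaf is the disjoint union of its two children;
- every node $U$ comes with an exceptional set $X_U$ of size at most $w$.

**Theorem 6.1.** *In time polynomial in $n$, one can find either a hub of $D$ or a decomposition of width $480d$.*

Fix a spanning tournament $T$ of $D$. We first construct a sequence of sparse cuts that is almost increasing.

**Lemma 6.2.** *In polynomial time one can find either a hub, or sets $\varnothing=A_0,A_1,\dots,A_r=V$ such that:*

- **(S1)** *$|A_i\setminus A_j|\le d$ whenever $i\le j$;*
- **(S2)** *$|A_{i+1}\setminus A_i|\le1$ for all $i<r$;*
- **(S3)** *for each $i$, the arcs of $T$ leaving $A_i$ form a sparse set.*

*Proof.* We construct such a sequence for $T[U]$ recursively, starting with $U=V$. If $|U|\le d+1$, add the vertices one at a time and charge each arc to its tail.

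Let $|U|\ge d+2$. If $T[U]$ is $(d+1)$-strong, then $U$ is a hub by Lemma 4.1. Otherwise we find a partition $U=P\cup S\cup Q$ with $P,Q\ne\varnothing$, $|S|\le d$, and no arc of $T$ from $P$ to $Q$. By moving vertices into $S$ we may assume $|S|=d$.

Recursively obtain a sequence $Y_0,\dots,Y_p$ for $P\cup S$ and a sequence $Y_0',\dots,Y_q'$ for $S\cup Q$. Output
$$Y_0,\dots,Y_p,\quad P\cup Y_0',\dots,P\cup Y_q'.$$
Property (S1) holds because $Y_i\setminus(P\cup Y_j')\subseteq S$. Property (S2) holds because the step from $Y_p$ to $P\cup Y_0'$ adds no vertex.

For (S3), the new arcs leaving $Y_i$ go from $S$ to $Q$; charge them to their heads. The new arcs leaving $P\cup Y_j'$ go from $P$ to $S$; charge them to their tails. In each case the charged vertices had no previous charge for that cut, and each receives at most $d$ arcs.

Finally, $|U|-d=(|P\cup S|-d)+(|S\cup Q|-d)$, and both summands are positive. So the recursion has at most $n$ leaves, and $r=O(n^2)$. ∎

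**Lemma 6.3.** *Let $0\le i$ and $i+2\le j\le r$. In polynomial time one can find either a hub, or an index $h$ with $i<h<j$ and a set $W$ with $|W|\le46d$ such that every arc of $D-W$ leaving $A_h$ has its tail in $A_i$ and its head outside $A_j$.*

*Proof.* Put
$$A=A_i\cap A_j,\qquad B=A_j\setminus A_i,\qquad C=V\setminus(A_i\cup A_j).$$
Let $D'$ be $D[A\cup B\cup C]$ with all arcs from $A$ to $C$ deleted.

Suppose $D'$ has $40d$ disjoint paths from $A$ to $C$. Passing to subpaths, we may assume their interiors lie in $B$. These interiors are nonempty. By (S3) for $i$ and $j$, Lemma 4.3 gives a hub.

Otherwise Menger's theorem gives a set $S$ with $|S|<40d$ that meets every path from $A$ to $C$ in $D'$. Let $B_1$ be the set of vertices of $B\setminus S$ reachable from $A\setminus S$ in $D'-S$. Put $B_2=B\setminus(S\cup B_1)$. Then
$$D\text{ has no arc from }(A\setminus S)\cup B_1\text{ to }B_2,\text{ and none from }B_1\text{ to }C\setminus S.\tag{1}$$
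In particular, $T$ contains all arcs from $B_2$ to $B_1$. By (S3) and $(\ast)$, every index $p$ satisfies
$$|B_2\cap A_p|\le2d\qquad\text{or}\qquad|B_1\setminus A_p|\le2d.\tag{2}$$

Let $h>i$ be least with $|B_1\setminus A_h|\le2d$. Since $B_1\subseteq A_j$, (S2) gives $h\le j-1$. We have $|B_2\cap A_{h-1}|\le2d$: the set is empty if $h-1=i$, and otherwise this follows from (2). So $|B_2\cap A_h|\le2d+1$. Put
$$W=S\cup(A_i\setminus A_h)\cup(A_h\setminus A_j)\cup(B_1\setminus A_h)\cup(B_2\cap A_h).$$
Then $|W|\le46d$. An arc of $D-W$ leaving $A_h$ has its tail in $(A\setminus S)\cup B_1$ and its head in $B_2\cup(C\setminus S)$. By (1), it goes from $A$ to $C$. ∎

*Proof of Theorem 6.1.* Assume that no application of Lemmas 6.2 and 6.3 returns a hub.

**Step 1: an approximate decomposition.** Build a binary tree of index pairs with root $(0,r)$. A node $(i,j)$ with $j\ge i+2$ has children $(i,h)$ and $(h,j)$, where $h$ comes from Lemma 6.3. For $\alpha=(i,j)$, put $B_\alpha=A_j\setminus A_i$.

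At the root this set is $V$. At a leaf it has at most one vertex. At a non-leaf it is contained in the union of the sets of the two children.

We claim that each node $\alpha=(i,j)$ has a set $Y_\alpha$ with $|Y_\alpha|\le94d$ such that
$$D-Y_\alpha\text{ has no arc from }A_i\text{ to }B_\alpha,\text{ and none from }B_\alpha\text{ to }V\setminus A_j.\tag{3}$$
If $i=0$, there are no arcs of the first kind. Otherwise $i$ was the splitting index of an ancestor $(i',j')$ with $j'\ge j$. Let $W$ be the set found there. An arc from $A_i$ to $B_\alpha$ that avoids $W$ has its head in $A_j\setminus A_{j'}$. So by (S1), at most $47d$ vertices meet all arcs of the first kind.

Similarly, if $j<r$, then $j$ was the splitting index of an ancestor $(i',j')$ with $i'\le i$. An arc of the second kind either meets the set $W$ found there or has its tail in $A_{i'}\setminus A_i$. This proves the claim.

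Every vertex outside $B_\alpha$ lies in $A_i$ or outside $A_j$. So by (3), $Y_\alpha$ is exceptional for $B_\alpha$.

**Step 2: making the sets nested.** Call $v$ *central at $\alpha$* if $v\in B_\alpha\setminus Y_\alpha$ and $v$ has more than $96d$ in-neighbours and more than $96d$ out-neighbours in $B_\alpha$. Let $X_\alpha$ consist of $Y_\alpha$ and the non-central vertices of $B_\alpha$.

A semicomplete digraph has at most $2p+1$ vertices of out-degree at most $p$, and likewise for in-degree. Hence
$$|X_\alpha|\le94d+2(192d+1)\le480d.$$
We need two facts.

*(a) If $v$ is central at $\beta$, and $\alpha$ is an ancestor of $\beta$, then $v\in B_\alpha\cup Y_\alpha$.* By (S1), $|B_\beta\setminus B_\alpha|\le2d$. So $v$ has both an in-neighbour and an out-neighbour in $B_\alpha\setminus Y_\alpha$. No vertex outside $B_\alpha\cup Y_\alpha$ has both.

*(b) No vertex is central at two incomparable nodes.* Let the nodes be $\alpha=(i,j)$ and $\beta=(i',j')$, with $j\le i'$. Suppose $v$ is central at $\alpha$. By (3), all its out-neighbours lie in $A_j\cup Y_\alpha$. Also $B_\beta\cap A_j\subseteq A_j\setminus A_{i'}$, which has at most $d$ vertices. So $v$ has at most $95d$ out-neighbours in $B_\beta$.

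Now give each vertex $v$ a root-to-leaf path, as follows. Go from the root to the lowest node at which $v$ is central, which is well defined by (b). If there is no such node, stay at the root. Then continue to a leaf, always moving to a child $\gamma$ with $v\in B_\gamma$.

Let $U_\alpha$ be the set of vertices whose path contains $\alpha$. At each non-leaf, $U_\alpha$ is the disjoint union of the corresponding sets of its children. Every vertex central at $\alpha$ lies in $U_\alpha$. By (a) and the choice of the paths, $U_\alpha\subseteq B_\alpha\cup Y_\alpha$. Therefore
$$U_\alpha\setminus X_\alpha=B_\alpha\setminus X_\alpha,$$
and $X_\alpha$ is exceptional for $U_\alpha$.

At a leaf, $|U_\alpha|\le94d+1$. Split these sets further into singletons in any way, using each new set as its own exceptional set. Finally, remove empty nodes and suppress nodes with one child. ∎

## 7. Dynamic programming

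**Lemma 7.1.** *Given a decomposition of width $O(k)$, one can compute $\mathrm{opt}$ in $2^{O(k\log k)}n^{O(1)}$ steps.*

*Proof.* Add the terminals to every exceptional set. Let $w=O(k)$ bound the sizes of the resulting sets.

**Signatures.** Fix a node $U$ and write $X=X_U$. A *fragment* at $U$ is a possibly empty family of disjoint paths in $D[U]$. A *signature* is a multiset of at most $n$ pairs from $(X\cup\{*\})^2$, in which each vertex of $X$ occurs at most once as a first label and at most once as a second label. There are at most $(w+2)^w2^w(n+1)$ signatures.

The first vertex $u$ of a path *fits* a label $\lambda$ in the following cases:

- $u\in X$ and $\lambda=u$;
- $u\notin X$ and $\lambda=*$;
- $u\notin X$, $\lambda\in X\setminus U$ and $\lambda\to u$.

For a last vertex the definition is the same, with the arc reversed. A fragment *fits* a signature if its paths correspond bijectively to the pairs so that all ends fit their labels.

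The *segments* of a solution $L$ in $U$ are its maximal subpaths inside $U$. We label their ends as follows. An end in $X$ is labelled by itself. Any other first vertex is not a terminal, so it has a predecessor on $L$ outside $U$. Its label is that predecessor if the predecessor lies in $X$, and $*$ otherwise. Last vertices are labelled in the same way using successors. This gives a signature $\sigma_U(L)$, which the segments fit.

**Exchange.** If a fragment fits $\sigma_U(L)$, then substituting its paths for the corresponding segments of $L$ gives a solution. Indeed, ends in $X$ are unchanged, and a label in $X\setminus U$ guarantees the required arc. For the label $*$, the required arc exists because all vertices of $U\setminus X$ have the same in-neighbours and out-neighbours outside $U\cup X$.

**Joins.** Let $U$ have children $U_1,U_2$, with fragments $\Phi_1,\Phi_2$. Call their paths *pieces*. A *join* is a fragment at $U$ formed by concatenating pieces along arcs of $D$, using every piece exactly once, with consecutive pieces coming from different children. Given a signature $\sigma$, we show how to find a join that fits $\sigma$, if there is one, in time $2^{O(w\log w)}n^{O(1)}$.

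Put $X^*=X_U\cup X_{U_1}\cup X_{U_2}$. A piece is *special* if it meets $X^*$, and *ordinary* otherwise. There are at most $3w$ special pieces.

Each vertex of either of the sets $U_1\setminus X^*$ and $U_2\setminus X^*$ is joined to the other set in one direction only. So all arcs between these sets have the same direction, say from $U_1$ to $U_2$. Thus any ordinary piece of $\Phi_1$ can be followed by any ordinary piece of $\Phi_2$, and never the other way round. In particular, no three ordinary pieces are consecutive.

Call a path of the desired join *plain* if it has only ordinary pieces and corresponds to the pair $(*,*)$. At most $5w$ paths are not plain, and together they have $O(w)$ pieces. Enumerate their labels and their sequences of pieces, naming each special piece and writing each ordinary piece as a blank marked 1 or 2. There are $2^{O(w\log w)}$ such patterns. Keep those that use every special piece once and account for all of $\sigma$ except some number $b$ of pairs $(*,*)$.

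Whether two blanks may be consecutive depends only on their marks. Every other condition on arcs or labels involves at most one blank. So bipartite matching decides whether the blanks can be filled with distinct ordinary pieces.

The numbers $n_1,n_2$ of ordinary pieces left over in $\Phi_1,\Phi_2$ depend only on the pattern. These pieces can be formed into exactly $b$ plain paths if and only if $\max(n_1,n_2)\le b\le n_1+n_2$. This completes the search for a join.

**The algorithm.** Process the nodes with children before parents. For each signature, store a heaviest *candidate* that fits it, if there is one. At a leaf, the candidates are the empty fragment and the one-vertex path. At any other node, they are the joins found by the procedure above, over all pairs of fragments stored at the two children. This takes $2^{O(w\log w)}n^{O(1)}$ steps in total.

At the root, any fragment that fits $\sigma_0=\{(s_1,t_1),\dots,(s_k,t_k)\}$ is a solution. It remains to show that an optimal solution is stored for $\sigma_0$ whenever a solution exists.

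We maintain an optimal solution $L$ with the following property: at each processed node whose parent has not been processed, the segments of $L$ form a stored fragment.

Consider the next node $U$. If it is a leaf, the segments of $L$ in $U$ form a candidate. Otherwise they form a join of two stored fragments, and all joins of these two fragments have the same weight. In either case a fragment is stored for $\sigma_U(L)$, and it is at least as heavy as the segments of $L$. Substitute it into $L$. The solution remains optimal, and its segments in nodes disjoint from $U$ do not change. So the property is preserved.

At the root we have $\sigma_V(L)=\sigma_0$, so the fragment stored for $\sigma_0$ is optimal. ∎

## 8. Proofs of the main results

*Proof of Theorem 1.* Apply Theorem 6.1. If it returns a hub, make the hub a clique and apply Lemma 5.1. By Lemmas 3.2 and 5.1, this preserves $\mathrm{opt}$ and removes a vertex. After at most $n$ rounds, each taking polynomial time, we obtain a decomposition of width $480d=O(k)$. Lemma 7.1 then computes $\mathrm{opt}$.

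An optimal solution of the original instance is found by self-reduction. For each non-terminal out-neighbour $v$ of $s_1$, compute the optimum in $D-s_1$ with $v$ in place of $s_1$. If $s_1\to t_1$, also compute the optimum for the other $k-1$ pairs in $D-\{s_1,t_1\}$. These values identify the first arc of the first path of some optimal solution. Repeating this step constructs the solution with $O(n^2)$ computations of $\mathrm{opt}$. ∎

*Proof of Corollary 2.*

(1) The disjoint case is immediate. For congestion $c$ we may assume $c\le k$. Replace each vertex by a clique of $c$ copies, with the arcs between copies of different vertices inherited from $D$. A request with $s_i=t_i$ is removed together with one copy of that vertex. Give the remaining occurrences of terminals distinct copies, and answer no if there are too few. Disjoint paths exist in the new semicomplete digraph exactly when paths of congestion at most $c$ exist in $D$.

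(2) Take $k=1$ and unit weights.

(3) Unless the prescribed arcs form disjoint paths, the answer is immediate. Otherwise delete the interior vertices of these paths, and try each of their at most $(k-1)!$ cyclic orders. For each order, use Theorem 1 with unit weights to link the last vertex of each path to the first vertex of the next. The required cycle exists exactly when one of these instances has a solution covering all remaining vertices. ∎
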